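\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathbb X}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\arccosh}{arccosh}

\title[Moments of the analytic rank]{An unconditional determination of the moments of the analytic rank of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a fixed elliptic curve over $\mathbb Q$, we show unconditionally that the proportion of quadratic twists with $|d|\le D$ whose analytic rank $r$ is at least $R$ is $O(5^{-R})$, uniformly in $D$ and $R$. Combined with the recent proof of the density form of Goldfeld's Conjecture, this shows that every moment of $r$ tends to $\frac12$, and that the average of $z^r$ tends to $\frac{1+z}2$ for $|z|\le5$. Previously only the first moment had been determined, and the second was not known to be bounded without the Riemann Hypothesis. The main new ingredient is a polynomial which combines the central derivatives of order less than $R$ into a single sum.
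\end{abstract}
\maketitle

\section{Introduction and statement of results}

Fix an elliptic curve $E:y^2=x^3+ax+b$ over $\mathbb Q$, of conductor $N_E$. For squarefree $d\ne0$, let $\ran(E_d)$ be the order of vanishing at $s=1$ of the $L$-function of the twist
$$E_d:\ dy^2=x^3+ax+b.$$
Goldfeld \cite{Go} predicted that $\ran(E_d)$ has mean value $\frac12$. Most of the early progress relied on the Riemann Hypothesis for elliptic curve $L$-functions (ECRH). Under this hypothesis the mean was bounded by $3.25$ in \cite{Go} and by $\frac32$ by Heath-Brown \cite{HB2}, and the higher moments were bounded by Miller and Wong \cite{MW}. Fiorilli \cite[Theorem 1.1]{Fi} obtained the exact value $\frac12$, for $d$ coprime to $N_E$, from ECRH and a further hypothesis on cancellation among the nonreal zeros.

Both hypotheses have since been removed. Smith \cite{Sm1,Sm2} proved that the $2^\infty$-Selmer corank of $E_d$ is $0$ for half of the twists and $1$ for the other half. A recent preprint of OpenAI transfers this to analytic ranks (see also Burungale and Tian \cite{BT} for rank zero).

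\begin{theoremA}[{\cite[Theorems 1.1 and 1.2]{OA1}}]
If the $2^\infty$-Selmer corank of an elliptic curve over $\mathbb Q$ is $0$ or $1$, then it equals the analytic rank. For every $E$, the squarefree $d$ with $\ran(E_d)=0$ and those with $\ran(E_d)=1$ each have density $\frac12$, when ordered by $|d|$.
\end{theoremA}

Theorem A does not determine any moment, since the exceptional twists could have rank of order $\log|d|$. A second preprint \cite{OA2} shows that $O(D/R^2)$ twists with $|d|\asymp D$ have analytic rank larger than $R$, for $R\le(\log D)^{3/5}$, and deduces that the mean is $\frac12$. This estimate is too weak to bound the second moment. The same preprint determines all moments of the \emph{algebraic} rank, using work of Koymans and Smith, and leaves open the higher moments of the analytic rank.

We determine all of them, as well as a range of exponential moments. A star on a sum restricts it to nonzero squarefree integers, and $N(D)$ is the number of these with $|d|\le D$. We put
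$$\theta_0:=\frac{\pi}{2\arccosh\frac32}=1.632\ldots,\qquad e^{\theta_0}=5.11\ldots$$

\begin{theorem}\label{main}
Let $E$ be any elliptic curve over $\mathbb Q$. For every integer $k\ge1$ and every complex number $z$ with $|z|<e^{\theta_0}$ we have
\begin{equation}\label{limits}
\lim_{D\to\infty}\frac1{N(D)}\sums_{|d|\le D}\ran(E_d)^k=\frac12,\qquad
\lim_{D\to\infty}\frac1{N(D)}\sums_{|d|\le D}z^{\ran(E_d)}=\frac{1+z}2.
\end{equation}
The same holds for the averages over $d$ coprime to $N_E$.
\end{theorem}

The case $k=1$ is the conclusion of \cite[Theorem 1.1]{Fi} and of \cite{OA2}. Theorem \ref{main} follows from Theorem A and the next estimate, whose proof occupies most of the paper and uses no result from \cite{OA1,OA2,Sm1,Sm2}.

\begin{theorem}\label{tail}
Fix $\theta<\theta_0$, for instance $\theta=\log5$. Uniformly for $D\ge1$ and $R\ge0$,
\begin{equation}\label{tailbound}
\#\{0<|d|\le D\text{ squarefree}:\ \ran(E_d)\ge R\}\ll_{E,\theta}De^{-\theta R}.
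\end{equation}
\end{theorem}

For most curves, the uniformity in \eqref{tailbound} also gives an error term.

\begin{theorem}\label{rate}
Suppose that $E(\mathbb Q)[2]=0$, or more generally that $E$ satisfies \cite[Assumption 1.1]{Sm1}. Then the averages in \eqref{limits} differ from their limits by $O(\exp(-c\sqrt{\log\log\log D}))$, where $c>0$ and the implied constant depend on $E$ and on $k$ or $z$.
\end{theorem}

\begin{remark}
We expect \eqref{limits} to hold for all $z$, but we have not proved this unconditionally. If the average of $z^{\ran(E_d)}$ is bounded for some $z>1$, then $\ran(E_d)\le\log|d|/\log z+O(1)$ for every $d$. The full range would therefore give $\ran(E_d)=o(\log|d|)$, which to our knowledge is open. It does follow from ECRH, by a short argument in the manner of \cite{HB2,MW}.
\end{remark}

\begin{theorem}\label{ecrh}
Under ECRH, \eqref{tailbound} holds for every $\theta$, and \eqref{limits} holds for every $z\in\mathbb C$.
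\end{theorem}

\begin{remark}
For newforms of prime level, exponential decay was proved by Heath-Brown and Michel \cite{HM}, and linear combinations of high derivatives were used by Kowalski, Michel and VanderKam \cite{KMV}. Both papers rest on a second moment with a mollifier whose length is a power of the conductor. For quadratic twists even the plain second moment was evaluated only recently, by Li \cite{Li}.

We take from \cite{OA2} the following way around this difficulty. A high derivative is a sum over $n\lesssim D$ whose weight is small near $n=D$. One cuts it into pieces, uses shorter mollifiers for longer pieces, and compares with a random model. It is then enough to know the second moment up to a power of $\log D$.

Three further ideas lead to \eqref{tailbound}. First, we combine the derivatives of order less than $R$ so that the weight is exponentially close (in $R$) to a pure power $n^{-\alpha}$ for small $n$, and exponentially small for larger $n$. Second, we estimate the pieces with $n<D^{1/(2k-1)}$ by a $2k$-th moment; the constant $\theta_0$ comes from fitting the weight to these ranges. Third, we pass from one mollifier to another through approximate inverses, which fail with exponentially small probability in the whole range $R\le\log D$.
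\end{remark}

\section{Preliminaries and a second moment bound}

Implied constants may depend on $E$. The letter $C$ denotes an absolute constant which may change from line to line, $\tau_j$ is the $j$-fold divisor function, $\tau=\tau_2$, and $\MM V(s)=\int_0^\infty V(y)y^{s-1}dy$. We move the central point to $s=0$ and write
$$L_d(s):=L(E_d,1+s)=\sum_{n\ge1}\frac{\lambda_d(n)}{n^{1/2+s}}.$$
Each Euler factor is a product of two terms $(1-\alpha p^{-1/2-s})^{-1}$ with $|\alpha|\le1$. By modularity \cite{BCDT}, $L_d$ is entire, grows polynomially in vertical strips, and satisfies
\begin{equation}\label{fe}
\Lambda_d(s):=Q_d^s\,\Gamma(1+s)L_d(s)=\varepsilon_d\Lambda_d(-s),\qquad Q_d=\frac{\sqrt{N_{E_d}}}{2\pi}\asymp|d|,\quad\varepsilon_d=\pm1.
\end{equation}

Let $q=2N_E$. Put $\lambda(n)=\lambda_1(n)$ if $(n,q)=1$ and $\lambda(n)=0$ otherwise, and let $\mu_E$ be the Dirichlet inverse of $\lambda$. Then $|\lambda(n)|,|\mu_E(n)|\le\tau(n)$. For $m\in\mathbb Z$ and odd $n$ let $\chi_m(n)=(\frac mn)$, and define
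$$B_m(V):=\sum_n\frac{\lambda(n)\chi_m(n)}{\sqrt n}V(n).$$
If $m=db^2$ with $d$ squarefree, then
\begin{equation}\label{H}
L_d(s)=H_m(s)\sum_n\frac{\lambda(n)\chi_m(n)}{n^{1/2+s}},
\end{equation}
where $H_m$ is the product of the Euler factors of $L_d$ at the primes dividing $qb$. If $b$ is $1$ or a prime, then $H_m$ is holomorphic and $|H_m(s)|\asymp1$ for $\Re s\ge-\frac38$.

Let $w(x)=e^{-\pi x^2}$. Let $\delta(n)=\varphi(n)/n$ if $n$ is a square, and $\delta(n)=0$ otherwise. For odd $n$, Poisson summation gives
\begin{equation}\label{poisson}
\sum_{m\in\mathbb Z}w\Big(\frac mX\Big)\chi_m(n)=X\delta(n)+\frac X{\sqrt n}\sum_{k\ne0}\gamma_k(n)\,w\Big(\frac{kX}n\Big),
\end{equation}
where $\sqrt n\,\gamma_k(n)=\big(\frac{1-i}2+(\frac{-1}n)\frac{1+i}2\big)\sum_{m\bmod n}\chi_m(n)e^{2\pi imk/n}$; see \cite[Lemma 2.3]{Li}. The function $\gamma_k$ is multiplicative, and is evaluated at prime powers in \cite[Lemma 2.3]{So}. For $k=db^2$ with $d$ squarefree, this evaluation gives
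\begin{equation}\label{gauss}
\gamma_k(p)=\chi_k(p),\qquad\gamma_k(p^j)=0\ \text{ for }j\ge v_p(k)+2,\qquad|\gamma_k(n)|\le(b^2,n)^{1/2}.
\end{equation}
For $0<\epsilon\le\frac18$ we measure the second moment by
$$Z(\epsilon):=\sup_{\Re s=\epsilon}\ (1+|s|)^{-6}\sums_d\frac{|L_d(s)|^2}{|d|^{1+\epsilon}}.$$

\begin{lemma}\label{twisted}
Let $0<\epsilon\le\frac18$, $\eta>0$, $X\ge1$ and $(\ell,q)=1$. Let $V$ be smooth on $(0,\infty)$, and suppose that $\MM V(v)$ converges absolutely and decays faster than any power of $|v|$ in the strip $\frac12\le\Re v\le3$. Put $I(V)=\int_{(1/2+2\epsilon)}|\MM V(v)|(1+|v|)^3|dv|$. Then
\begin{multline*}
\sum_{m\in\mathbb Z}w\Big(\frac mX\Big)\chi_m(\ell)|B_m(V)|^2=X\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{\sqrt{n_1n_2}}V(n_1)\overline{V(n_2)}\,\delta(\ell n_1n_2)\\
+O_\eta\big(\epsilon^{-C}Z(\epsilon)X^{-\epsilon}\ell^{\frac12+\epsilon+\eta}I(V)^2\big).
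\end{multline*}
\end{lemma}

\begin{proof}
Open the square and apply \eqref{poisson}. By Mellin inversion, the frequency $k\ne0$ contributes
\begin{equation}\label{triple}
\frac1{(2\pi i)^3}\iiint\MM w(u)\,\MM V(v_1)\,\MM\overline V(v_2)\,X^{1-u}\ell^{u-\frac12}\,\frac{F_k(s_1,s_2)}{|k|^u}\,ds_1\,ds_2\,du,
\end{equation}
where $\Re u=1+\epsilon$, $\Re s_i=2$, $v_i=s_i+u-\frac12$ and
$$F_k(s_1,s_2)=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)\gamma_k(\ell n_1n_2)}{n_1^{1/2+s_1}n_2^{1/2+s_2}}.$$

Write $k=db^2$ with $d$ squarefree, and let $\Re s_i\ge\epsilon$. By \eqref{gauss}, the Euler factor of $F_k$ at $p\nmid qb\ell$ is
$$1+\lambda(p)\chi_d(p)\big(p^{-\frac12-s_1}+p^{-\frac12-s_2}\big)+O(p^{-1-2\epsilon}).$$
Its quotient by the Euler factor of $L_d(s_1)L_d(s_2)$ is thus $1+O(p^{-1-2\epsilon})$. At $p\mid q$ the factor of $F_k$ is $1$. At the remaining primes, which divide $b\ell$, it is a finite sum of modulus at most
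$$\sum_{j\le v_p(k)+1}\tau_4(p^j)p^{-j/2}\big(b^2,p^{j+v_p(\ell)}\big)^{1/2}\le\tau_5\big(p^{2v_p(b)+2}\big)\,\big(b,p^{v_p(\ell)}\big).$$
The inverse Euler factors of $L_d(s_i)$ have modulus at most $4$. Hence $F_k$ continues holomorphically to $\Re s_i>0$, and for $\Re s_i\ge\epsilon$,
$$F_k(s_1,s_2)\ll\epsilon^{-C}\tau(b\ell)^C(b,\ell)\,|L_d(s_1)L_d(s_2)|.$$

We move the lines in \eqref{triple} to $\Re s_i=\epsilon$, so that $\Re v_i=\frac12+2\epsilon$. Since $\sum_b\tau(b\ell)^C(b,\ell)b^{-2}\ll_\eta\ell^\eta$, the Cauchy--Schwarz inequality in $d$ gives
$$\sum_{k\ne0}\frac{|F_k(s_1,s_2)|}{|k|^{1+\epsilon}}\ll_\eta\epsilon^{-C}\ell^\eta Z(\epsilon)(1+|s_1|)^3(1+|s_2|)^3.$$
The lemma follows, because $1+|s_i|\ll(1+|v_i|)(1+|u|)$ and $\MM w(u)=\frac12\pi^{-u/2}\Gamma(u/2)$ decays exponentially.
\end{proof}

The next bound is not new. It is a weak form of Li's theorem \cite{Li}, and a version for elliptic curves is in \cite{OA2}. For completeness we give a short proof, based on Li's idea of replacing $d$ by $dp^2$.

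\begin{proposition}\label{second}
For $0<\epsilon\le\frac18$ we have $Z(\epsilon)\ll\epsilon^{-C}$.
\end{proposition}

\begin{proof}
Let $\Re s_0=\epsilon$, $T=1+|s_0|$, $D\ge1$ and $D\le|d|<2D$. By \eqref{fe} and a contour shift, $L_d(s_0)=\mathcal I(s_0)+\varepsilon_d\mathcal I(-s_0)$, where
$$\mathcal I(\omega)=\frac1{2\pi i}\int_{(2)}L_d(\omega+s)Q_d^{\omega+s-s_0}\frac{\Gamma(1+\omega+s)}{\Gamma(1+s_0)}e^{s^2}\frac{ds}s.$$
Let $\omega=\pm s_0$, $\sigma=\epsilon-\Re\omega\in\{0,2\epsilon\}$ and $V_x(y)=y^{-\omega}e^{-y/x}$. Let $m=d$, or $m=dp^2$ with $p$ prime. By \eqref{H}, on the line $\Re s=2$ we have
$$\Gamma(s)L_d(\omega+s)=H_m(\omega+s)\int_0^\infty B_m(V_x)x^{-s}\frac{dx}x.$$
Therefore $\mathcal I(\omega)=\int_0^\infty B_m(V_x)\mathcal K(x)\,dx/x$, with
$$\mathcal K(x)=\frac1{2\pi i}\int_{(2)}H_m(\omega+s)Q_d^{\omega+s-s_0}x^{-s}\frac{\Gamma(1+\omega+s)}{\Gamma(1+s_0)\Gamma(1+s)}e^{s^2}ds.$$
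The integrand is holomorphic for $\Re s\ge-\frac14$. Stirling's formula on the lines $\Re s=-\frac14$ and $\Re s=2$ gives $\mathcal K(x)\ll(DT)^{-\sigma}\mathcal K_0(x/DT)$, where $\mathcal K_0(y)=\min(y^{1/4},y^{-2})$. By Cauchy--Schwarz,
\begin{equation}\label{afe}
|\mathcal I(\omega)|^2\ll(DT)^{-2\sigma}\int_0^\infty|B_m(V_x)|^2\,\mathcal K_0\Big(\frac x{DT}\Big)\frac{dx}x.
\end{equation}
We note that $V_x(n)\ll x^\sigma n^{-\epsilon}e^{-n/2x}$, and that $\sum_{n_1n_2=\square}\tau(n_1)\tau(n_2)(n_1n_2)^{-1/2-\epsilon}\ll\epsilon^{-10}$.

We first check that $Z(\epsilon)$ is finite. Heath-Brown's large sieve \cite[Corollary 2]{HB1} gives, for any complex $a_n$,
$$\sums_{|d|\le2D}\Big|\sum_{n\le N,\ n\text{ odd}}a_n\chi_d(n)\Big|^2\ll_\eta(DN)^\eta(D+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|.$$
Applying this on dyadic ranges of $n$, we get $\sum^*_{|d|\le2D}|B_d(V_x)|^2\ll_\epsilon x^{2\sigma}(D+x)^{1+\epsilon/2}$. Then \eqref{afe} with $m=d$ gives $\sum^*_{D\le|d|<2D}|L_d(s_0)|^2\ll_\epsilon(DT)^{1+\epsilon/2}$, and so $Z(\epsilon)<\infty$.

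Next, $\MM V_x(v)=x^{v-\omega}\Gamma(v-\omega)$, whence $I(V_x)\ll x^{1/2+\epsilon+\sigma}T^3$. Lemma \ref{twisted} with $\ell=1$ gives
$$\sum_mw\Big(\frac mX\Big)|B_m(V_x)|^2\ll\epsilon^{-C}x^{2\sigma}\big(X+Z(\epsilon)X^{-\epsilon}x^{1+2\epsilon}T^6\big).$$
Let $Y\ge2$ and $X=DY^2$. We average \eqref{afe} with $m=dp^2$ over the $\gg Y^{1/2}$ primes $p\le Y$, and sum over $d$. The integers $dp^2$ are distinct and lie in $[-2X,2X]$. The integral over $x$ converges since $1+2\epsilon+2\sigma\le\frac74$, and we obtain
$$\sums_{D\le|d|<2D}\frac{|L_d(s_0)|^2}{T^6|d|^{1+\epsilon}}\ll\epsilon^{-C}\Big(\frac{Y^{3/2}}{T^6D^\epsilon}+\frac{T^2}{Y^{1/2}}Z(\epsilon)\Big).$$
For $D=2^j$, choose $Y^{1/2}=Y_0\epsilon^{-C}(j+1)^2T^2$ with $Y_0$ large in terms of $E$. Summing over $j\ge0$ and taking the supremum over $s_0$ yields $Z(\epsilon)\le\frac12Z(\epsilon)+O(\epsilon^{-4C-7})$.
\end{proof}

\section{Large analytic rank in terms of a weighted sum}

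From now on $D$ is large, $\LL=\log D$, and $\DD$ is the set of squarefree $d$ with $D\le|d|<2D$. For a function $g$ on $[0,\infty)$ we put
$$S_m(g):=\sum_n\frac{\lambda(n)\chi_m(n)}{\sqrt n}\,g\Big(\frac{\log n}\LL\Big).$$
We also set $\beta(x):=\min(\frac1x-1,\frac12)$ for $0\le x\le1$. The relevant feature of this function is that $\beta(1-\frac1{2k+1})=\frac1{2k}$ for all $k\ge1$. The aim of this section is the following result.

\begin{proposition}\label{weight}
Given $1\le\theta<\theta_0$ and $C_0\ge1$, there are $C_1\ge C_0$ and $c_1>0$ with the following property. Fix an integer $K\ge1$, let $R\le\LL$ be a sufficiently large integer, and put $A=C_1R$. For each $d\in\DD$ there is a function $W_d\in C^K[0,\infty)$ such that
\begin{equation}\label{vanish}
\ran(E_d)\ge R\quad\Longrightarrow\quad S_d(W_d)=0,
\end{equation}
and such that for $0\le i\le K$,
\begin{align}
\big(W_d(\nu)-e^{-A\nu}\big)^{(i)}&\ll R^{4K}e^{-c_1R}&&(\nu\ge0),\label{Wa}\\
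W_d^{(i)}(\nu)&\ll R^{4K}e^{-\theta R\beta(1-\nu)}(1-\nu+\LL^{-1})^K&&(0\le\nu\le1),\label{Wb}\\
W_d^{(i)}(\nu)&\ll R^{4K}e^{-\theta R/2}\LL^{-K}D^{-3(\nu-1)}&&(\nu\ge1).\label{Wc}
\end{align}
The implied constants and the lower bound on $R$ depend only on $E,\theta,C_0$ and $K$.
\end{proposition}

It will matter that $C_1$ and $c_1$ do not depend on $K$. We need two lemmas on polynomials. We write $T_n$ for the Chebyshev polynomials, and refer to \cite{Ri} for the classical facts used below.

\begin{lemma}\label{cheb}
Fix $1\le\theta<\theta_0$. There are finitely many $a_i\in[\frac23,1)$ and $\kappa_i>0$, with $\sum\kappa_i<1$, such that for $R\ge1$ and $n_i=\lfloor\kappa_iR\rfloor$,
$$\Pi(x):=\prod_i\frac{T_{n_i}(x/a_i)}{T_{n_i}(1/a_i)}\ll e^{-\theta R\beta(x)}\qquad(0\le x\le1).$$
\end{lemma}

\begin{proof}
Let $\Phi_a(x)=\arccosh(1/a)-\arccosh\max(x/a,1)$, so that $|T_n(x/a)/T_n(1/a)|\le2e^{-n\Phi_a(x)}$. It suffices to arrange that $\sum\kappa_i\Phi_{a_i}\ge\theta\beta$ on $[0,1]$. The function
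$$\kappa(a)=\frac2\pi\int_{2/3}^a\frac{dv}{v\sqrt{a^2-v^2}}=\frac2{\pi a}\arccosh\frac{3a}2$$
increases from $0$ to $1/\theta_0$ on $[\frac23,1]$, because $y/\cosh y$ increases on $[0,1]$ and $\arccosh\frac32<1$. For $\frac23\le x\le1$, integration by parts gives
$$\int_{2/3}^x\arccosh\frac xa\,d\kappa(a)=\frac2\pi\int_{2/3}^x\int_v^x\frac{x\,da}{a\sqrt{(x^2-a^2)(a^2-v^2)}}\,\frac{dv}v=\int_{2/3}^x\frac{dv}{v^2}=\frac32-\frac1x.$$
It follows that $\int_{2/3}^1\Phi_a(x)\,d\kappa(a)=\beta(x)$ for $0\le x\le1$.

It remains to discretize. Take $\theta<\theta'<\theta_0$ and $\kappa_0=\frac12(1-\theta'/\theta_0)$, and choose $a_0\in[\frac23,1)$ with $\kappa_0\ge3\sqrt{1-a_0^2}$. For $a_0\le x\le1$,
$$\kappa_0\Phi_{a_0}(x)=\kappa_0\int_x^1\frac{dy}{\sqrt{y^2-a_0^2}}\ge3(1-x)\ge\theta\beta(x).$$
On $[0,a_0]$ the function $\beta$ is bounded away from $0$. Since $\Phi_a(x)$ is jointly continuous, a sufficiently fine left-endpoint Riemann--Stieltjes sum $\sum_{i\ge1}\kappa_i\Phi_{a_i}$ for $\theta'\int\Phi_a\,d\kappa(a)$ exceeds $\theta\beta$ on that interval. All the $\Phi_{a_i}$ are nonnegative, and $\sum_{i\ge0}\kappa_i=\kappa_0+\theta'/\theta_0<1$.
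\end{proof}

We now modify $\Pi$, at a small cost in the degree, so that it imitates an exponential near $x=1$.

\begin{lemma}\label{poly}
Given $1\le\theta<\theta_0$ and $C_0\ge1$, there are $C_1\ge C_0$ and $c,\rho\in(0,\frac14]$ with the following property. Fix $K\ge1$ and $\varepsilon=\pm1$, let $R$ be a sufficiently large integer, and put $A=C_1R$. There is a real polynomial $P$ of degree less than $R$, divisible by $x^{2K}$, such that $P(-x)=\varepsilon P(x)$ and
\begin{align}
P(x)&\ll e^{-\theta R\beta(x)}&&(0\le x\le1),\label{P1}\\
P(x)&=e^{A(x-1)}+O(e^{-cR})&&(x\in\mathbb C,\ |x-1|\le2\rho).\label{P2}
\end{align}
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{cheb}, put $\kappa^*=1-\sum\kappa_i$, $\rho_1=\frac12(1-\max a_i)$ and $P_1(x)=x^{2K}\Pi(x)$. We assume that $R>4K/\kappa^*$, so that $\deg P_1<(1-\kappa^*/2)R$. The polynomial $P_1$ is even or odd, $P_1(1)=1$, and its zeros $x_j$ are real and at most $1-2\rho_1$. Writing $y=1-x$, we have
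$$P_1(x)=\prod_j\Big(1-\frac y{1-x_j}\Big),\qquad|P_1(\pm x)|\le e^{R|y|/\rho_1}\quad(x\in\mathbb C).$$
The product shows that $1/P_1(x)=\sum_{j\ge0}u_jy^j$ with $u_j\ge0$, and that this sum is at most $e^{Ry/\rho_1}$ for $0\le y\le\rho_1$. Let $U(x)=\sum_{j<2R}u_jy^j$. For $|y|\ge\rho_1$ we have $|U(x)|\le e^R(|y|/\rho_1)^{2R}$. Consequently
\begin{equation}\label{U}
|U(x)|\le e^{2R|y|/\rho_1}\quad(x\in\mathbb C),\qquad\Big|U(x)-\frac1{P_1(x)}\Big|\le e^{-R}\quad(|y|\le\rho_1/e).
\end{equation}

Take $C_1=\max(C_0,4/\rho_1)$ and $F(x)=e^{A(x-1)}U(x)$. Then
$$|F(x)|\le\exp\big(A(\Re x-1+\tfrac12|x-1|)\big).$$
In particular $|F|\le1$ on $[-1,1]$, and $|F(x)|\le e^{-R}$ for $|x+1|\le\frac12$. On the ellipse $\mathcal E_\sigma=\{\cos(t+i\sigma):t\in\mathbb R\}$ we have
$$\Re x-1+|x-1|=(\cosh\sigma-1)(1+\cos t)\le2(\cosh\sigma-1).$$
The coefficients of the Chebyshev expansion $F=\sum b_jT_j$ thus satisfy $|b_j|\le2e^{2A(\cosh\sigma-1)-j\sigma}$. Let $P_2=\sum_{j\le\kappa^*R/2}b_jT_j$. Inside $\mathcal E_{\sigma/2}$ we have $|T_j|\le e^{j\sigma/2}$, and hence
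$$F-P_2\ll_\sigma\exp\big(R(2C_1(\cosh\sigma-1)-\kappa^*\sigma/4)\big)\le e^{-2cR},$$
once $\sigma>0$ and then $c\in(0,\frac14]$ are chosen small enough.

We set $P(x)=P_1(x)P_2(x)+\varepsilon P_1(-x)P_2(-x)$. It has the required degree, parity and divisibility. Since $P_2\ll1$ on $[-1,1]$, Lemma \ref{cheb} gives \eqref{P1}. Choose $\rho\le\rho_1/2e$ so small that for $|x-1|\le2\rho$ the points $\pm x$ lie inside $\mathcal E_{\sigma/2}$, and $|P_1(\pm x)|,|e^{A(x-1)}|\le e^{cR/2}$. For such $x$,
$$P(x)=e^{A(x-1)}P_1(x)U(x)+O(e^{-cR}),$$
and \eqref{P2} follows from \eqref{U}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
Let $P$ be given by Lemma \ref{poly} with $\varepsilon=\varepsilon_d$. Let $P_+$ equal $P$ on $[0,\infty)$ and $0$ elsewhere. With $\alpha=A/\LL\le C_1$ and $c_d=H_d(\alpha)\Gamma(1+\alpha)(Q_d/D)^\alpha\asymp1$, define
\begin{equation}\label{Wdef}
W_d(\nu)=\frac1{c_d}\sum_{f\mid q^\infty}\frac{\lambda_d(f)}{\sqrt f}\int_0^\infty P_+\Big(1-\nu+\frac1\LL\log\frac{uQ_d}{fD}\Big)e^{-u}du.
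\end{equation}
If $P_+(x)$ is replaced by $e^{A(x-1)}$, then the right hand side becomes exactly $e^{-A\nu}$.

Suppose that $\ran(E_d)\ge R$, and let $x^j$ be a monomial occurring in $P$. Then $1\le j<R$ and $(-1)^j=\varepsilon_d$, so $\Lambda_d(s)s^{-j-1}$ is entire and odd. Its integral along a vertical line vanishes. Expanding $L_d(s)$ and $\Gamma(1+s)$, we find that
$$0=\frac{j!}{2\pi i}\int_{(2)}\Lambda_d(s)\frac{ds}{s^{j+1}}=\sum_n\frac{\lambda_d(n)}{\sqrt n}\int_0^\infty\Big(\log\frac{uQ_d}n\Big)_+^je^{-u}du,$$
where $y_+=\max(y,0)$. Taking a linear combination of these identities, and separating from $n$ its largest divisor $f\mid q^\infty$, gives \eqref{vanish}.

For the estimates, let $\Omega(x)$ be $e^{-\theta R/2}$ for $x\le0$, $e^{-\theta R\beta(x)}$ for $0\le x\le1$, and $e^{C_2R(x-1)}$ for $x\ge1$, where $C_2=C_1+4+1/\rho$. This function is nondecreasing, and $\Omega(x+y)\le e^{C_2Ry}\Omega(x)$ for $y\ge0$. We have $P\ll\Omega$ on $[0,\infty)$. Indeed, this follows from \eqref{P1} and \eqref{P2} for $x\le1+\rho$, and from $|P(x)|\le(2x)^R\max_{[-1,1]}|P|$ for larger $x$. Markov's inequality for derivatives on $[0,\max(x,\frac12)]$ then gives $P^{(i)}(x)\ll R^{2i}\Omega(x)$ for $x\ge0$ and $i\le2K$. Since $x^{2K}$ divides $P$, Taylor's formula shows that
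\begin{equation}\label{Pder}
P_+^{(i)}(x)\ll R^{4K}x_+^K\,\Omega(x)\qquad(x\in\mathbb R,\ i\le K).
\end{equation}
With $c_1=\min(c,\rho)$ we also have
\begin{equation}\label{Pdiff}
\big(P_+(x)-e^{A(x-1)}\big)^{(i)}\ll R^{4K}e^{-c_1R}e^{(C_2+1)R(x-1)_+}\qquad(x\in\mathbb R,\ i\le K).
\end{equation}
For $|x-1|\le\rho$ this is Cauchy's estimate applied to \eqref{P2}. For other $x$, each of the two terms satisfies the bound separately.

Let $Q_d\le C_3D$ and $v=\log(2+C_3u)$. The argument of $P_+$ in \eqref{Wdef} is at most $1-\nu+v/\LL$. As $R\le\LL$, we have $e^{Rv/\LL}\le2+C_3u$, and any fixed power of this is integrable against $e^{-u}$. Moreover $\sum_{f\mid q^\infty}\tau(f)f^{-1/2}\ll1$. Hence \eqref{Pdiff} gives \eqref{Wa}, and \eqref{Pder} gives \eqref{Wb}. For $\nu\ge1$ the integrand vanishes unless $C_3uD^{1-\nu}\ge1$. We may then insert the factor $(C_3uD^{1-\nu})^3$, and \eqref{Pder} gives \eqref{Wc}.
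\end{proof}

\section{Upper bounds for mollified sums}

For functions $g,h$ on $[0,\infty)$ we put
$$M_m(h):=\sum_n\frac{\mu_E(n)\chi_m(n)}{\sqrt n}\,h\Big(\frac{\log n}\LL\Big),\qquad\|g\|_J:=\max_{0\le i\le J}\ \sup_{\nu\ge0}\ e^{2\nu}|g^{(i)}(\nu)|.$$
Let $J\ge2$ and $\|g\|_J<\infty$. Extend $g$ to $\nu<0$ by its Taylor polynomial of degree $J$ at $0$, multiplied by a fixed smooth cutoff. Fourier inversion for $e^\nu g(\nu)$ gives
\begin{equation}\label{fourier}
g(\nu)=\int_{\mathbb R}\widehat g(t)e^{-(1+it)\nu}dt,\qquad\widehat g(t)\ll_J\|g\|_J(1+|t|)^{-J}.
\end{equation}

Let $\XX$ be a random completely multiplicative function on the odd integers, with independent values at the primes. For $p\le D$, let $\XX(p)$ be $0$ with probability $1/p$, and otherwise $\pm1$ with equal probability. For $p>D$, let $\XX(p)=0$. Then $\EE\,\XX(n)=\delta(n)$ when all prime factors of $n$ are at most $D$. By \eqref{poisson} and \eqref{gauss},
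\begin{equation}\label{short}
\frac1D\sum_mw\Big(\frac mD\Big)\chi_m(n)=\EE\,\XX(n)+O(e^{-D})\qquad(n\le D^{1/2}\text{ odd}).
\end{equation}
We define $S_\XX$ and $M_\XX$ by replacing $\chi_m$ with $\XX$. These series converge absolutely for bounded weights.

\begin{lemma}\label{model}
For each integer $k\ge1$ there is $J_k\ge5$ such that
$$\EE|M_\XX(h)S_\XX(g)|^{2k}\ll_k\big(\|g\|_{J_k}\|h\|_{J_k}\big)^{2k}.$$
\end{lemma}

\begin{proof}
Let $F(t)=\sum_n\lambda(n)\XX(n)n^{-1/2-(1+it)/\LL}$, which is a finite Euler product. By \eqref{fourier},
$$M_\XX(h)S_\XX(g)=\iint\widehat g(t)\widehat h(t')\frac{F(t)}{F(t')}\,dt\,dt'.$$
Put $\Delta_p=\min(1,|t-t'|\log p/\LL)$. Expanding the logarithms of the Euler factors gives
$$\log\Big|\frac{F(t)}{F(t')}\Big|=\sum_{2<p\le D}\Big(c_p\XX(p)+O\Big(\frac{\Delta_p}p\Big)\Big),$$
with deterministic real numbers $c_p\ll\Delta_p/\sqrt p$. We have $\EE e^{2kc_p\XX(p)}\le e^{2k^2c_p^2}$, and Mertens' estimates give $\sum_{p\le D}\Delta_p/p\le\log(2+|t-t'|)+O(1)$. Therefore $\EE|F(t)/F(t')|^{2k}\le(2+|t-t'|)^{O_k(1)}$. The lemma follows from Minkowski's inequality and \eqref{fourier}.
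\end{proof}

We now return to the family $\DD$, and allow the weight to depend on $d$.

\begin{proposition}\label{mollified}
Fix $k\ge1$, $J\ge J_k+2$ and $\eta>0$. Let $0<\xi<a\le1$ and $0<b\le1$. Suppose that $h$ vanishes on $[b,\infty)$, and that for each $d\in\DD$ the function $g_d$ vanishes on $[a-\xi,\infty)$ and satisfies $\|g_d\|_J\le G$. Then
$$\frac1D\sum_{d\in\DD}|M_d(h)S_d(g_d)|^{2k}\ll\big(G\|h\|_J\,\xi^{-J}\big)^{2k}\big(1+\LL^CD^{\vartheta-1}\big),$$
where $\vartheta=a+(1+\eta)\big((2k-2)a+2kb\big)$.
\end{proposition}

\begin{proof}
We may assume that $\|h\|_J=1$. Choose a smooth $\phi$ supported in $[-1,a]$, equal to $1$ on $[0,a-\xi]$, with $\phi^{(i)}\ll_i\xi^{-i}$. Put $\phi_t(\nu)=\phi(\nu)e^{-(1+it)\nu}$ and $T=(1+|t|)/\xi$, so that $\phi_t^{(i)}\ll_iT^i$. Since $g_d=g_d\phi$ on $[0,\infty)$, \eqref{fourier} gives
$$S_d(g_d)\ll G\int_{\mathbb R}|S_d(\phi_t)|(1+|t|)^{-J}dt.$$
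By Minkowski's inequality and positivity, it suffices to show that
\begin{equation}\label{fixed}
\frac1D\sum_mw\Big(\frac mD\Big)|M_m(h)S_m(\phi_t)|^{2k}\ll T^{2kJ_k}\big(1+\LL^CD^{\vartheta-1}\big).
\end{equation}

With $Y=D^{(2k-2)a+2kb}$, we expand
$$|M_m(h)|^{2k}|S_m(\phi_t)|^{2k-2}=\sum_{\ell\le Y,\ (\ell,q)=1}\frac{c(\ell)\chi_m(\ell)}{\sqrt\ell},\qquad c(\ell)\ll\tau_{8k}(\ell).$$
For each $\ell$ we apply Lemma \ref{twisted} with $X=D$, $\epsilon=1/\LL$, $V(y)=\phi_t(\log y/\LL)$, and $\eta/2$ in place of $\eta$. The main terms contribute exactly $\EE|M_\XX(h)S_\XX(\phi_t)|^{2k}$ to \eqref{fixed}, and this is $\ll T^{2kJ_k}$ by Lemma \ref{model}. Five integrations by parts give $\MM V(v)\ll T^5|v|^{-5}D^{a/2}$ for $\Re v=\frac12+2\epsilon$, so that $I(V)\ll T^5D^{a/2}$. By Proposition \ref{second}, the error terms contribute
$$\ll\LL^CT^{10}D^{a-1}\sum_{\ell\le Y}\tau_{8k}(\ell)\ell^{\eta/2}\ll\LL^CT^{10}D^{\vartheta-1}.\qedhere$$
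\end{proof}

The last piece of $S_d(W_d)$ will not be mollified.

\begin{lemma}\label{unmollified}
Suppose that for each $d\in\DD$ we have $\|g_d\|_5\le G$, and that $D^{2\nu}g_d^{(i)}(\nu)$ is bounded as $\nu\to\infty$ for $i\le5$. Then $\frac1D\sum_{d\in\DD}|S_d(g_d)|^2\ll G^2\LL^C$.
\end{lemma}

\begin{proof}
Extend $g_d$ as in \eqref{fourier}. The function $\widetilde g_d(s)=\LL\int_{\mathbb R}g_d(\nu)D^{s\nu}d\nu$ is holomorphic for $0\le\Re s\le1$, and decays there at least like $|s|^{-5}$. By \eqref{H},
$$S_d(g_d)=\frac1{2\pi i}\int_{(1)}\widetilde g_d(s)\frac{L_d(s)}{H_d(s)}ds.$$
The convexity bound allows us to move the line to $\Re s=1/\LL$. This gives
$$S_d(g_d)\ll G\int_{\mathbb R}\Big|L_d\Big(\frac{1+it}\LL\Big)\Big|\frac{dt}{(1+|t|)^5}.$$
We conclude by Minkowski's inequality and Proposition \ref{second} with $\epsilon=1/\LL$.
\end{proof}

\section{Proof of the main results}

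\begin{proof}[Proof of Theorem \ref{tail}]
Fix $0<\eta\le\frac1{100}$, and put $\theta_1=(1-8\eta)(1-\eta)\theta_0$. For sufficiently large integers $R\le\LL$, call a subset of $\DD$ \emph{small} if it has
$$\ll DR^{O(1)}e^{-(\theta_1-2\eta)R}$$
elements. Here and below, constants depend on $E$ and $\eta$. We will show that the set of $d\in\DD$ with $\ran(E_d)\ge R$ is small.

This implies the theorem. Indeed $\theta_1-2\eta>1$, so for large $D$ the set is empty when $R=\lfloor\LL\rfloor$, and hence for all larger $R$. The case of bounded $R$ is trivial, and finitely many $d$ affect only the implied constant. It remains to sum over dyadic ranges and to take $\eta$ small.

We choose parameters in the following order. Proposition \ref{weight}, with $(1-\eta)\theta_0$ in place of $\theta$ and with $C_0=4/\eta$, provides $C_1$ and $c_1$. Fix an integer $k_*\ge\max(1/\eta,1/c_1)$, and put
$$b=\frac\eta{2k_*},\qquad J=2+\max_{k\le k_*}J_k.$$
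Let $C$ be admissible in both Proposition \ref{mollified} and Lemma \ref{unmollified}, and fix an integer $K\ge6J+C+5$. Let $A$ and $W_d$ be as in Proposition \ref{weight}. Finally, let $j_*=\lfloor\log\LL/\log2\rfloor$, and fix a smooth $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1-\eta]$ and to $0$ on $[1,\infty)$.

\medskip
\emph{Step 1: the mollifiers.} For $0\le j\le j_*$ put
$$e_j(\nu)=e^{-4^jA\nu},\qquad h_j(\nu)=e_j(\nu)\psi(2^j\nu/b).$$
Since $2^{-j_*}b\LL<\log2$, we have $M_d(h_{j_*})=1$. The function $e_j-h_j$ vanishes for $\nu\le2^{-j-1}b$, and $Ab/2\ge R/k_*$. Hence
\begin{equation}\label{hnorm}
\|e_j\|_J,\ \|h_j\|_J\ll(4^jR)^J,\qquad\|e_j-h_j\|_J\ll(4^jR)^Je^{-2^jR/k_*}.
\end{equation}
As $M_\XX(e_j)S_\XX(e_j)=1$, we have
$$M_\XX(h_j)S_\XX(h_j)-1=M_\XX(h_j-e_j)S_\XX(h_j)+M_\XX(e_j)S_\XX(h_j-e_j).$$
Lemma \ref{model} therefore gives
\begin{align*}
\EE\big(M_\XX(h_j)S_\XX(h_j)-1\big)^{2k_*}&\ll(4^jR)^{4k_*J}e^{-2^{j+1}R},\\
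\EE\big(M_\XX(h_0)S_\XX(h_j)\big)^{2k_*}&\ll(4^jR^2)^{2k_*J}.
\end{align*}
Both powers are nonnegative Dirichlet polynomials of length at most $D^{4k_*b}\le D^{1/2}$. By \eqref{short} and positivity, the same bounds hold for the averages over $d\in\DD$, up to an error $O(e^{-D/2})$. We apply Chebyshev's inequality and sum over $j$, recalling that $k_*\eta\ge1$ and $\theta_1<2$. It follows that outside a small set,
\begin{equation}\label{good1}
|M_d(h_j)S_d(h_j)|\ge\tfrac12,\qquad|M_d(h_0)S_d(h_j)|\le e^{\eta R}4^{(J+1)j}\qquad(0\le j\le j_*).
\end{equation}

\medskip
\emph{Step 2: a partition of $W_d$.} Put $\nu_k=(1-4\eta)/(2k-1)$ and $\Psi_k(\nu)=\psi(\nu/\nu_k)$. Let
$$\Theta_0=\Psi_2,\qquad\Theta_j(\nu)=\psi\big(2-2^j(1-\nu)\big)\quad(1\le j<j_*),\qquad\Theta_{j_*}=1.$$
Since $\Psi_{k_*}=1$ on the support of $h_0$, we have
\begin{equation}\label{partition}
W_d=h_0+\sum_{k=2}^{k_*}f_{d,k}+\sum_{j=1}^{j_*}g_{d,j},
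\end{equation}
where
$$f_{d,k_*}=(W_d-h_0)\Psi_{k_*},\qquad f_{d,k}=W_d\,(\Psi_k-\Psi_{k+1})\quad(k<k_*),\qquad g_{d,j}=W_d\,(\Theta_j-\Theta_{j-1}).$$
For $k\ge1$ and $(1-\eta)\nu_{k+1}\le\nu\le1$ we have
\begin{equation}\label{betalow}
\beta(1-\nu)\ge\frac{1-5\eta}{2k+5\eta}\ge\frac{1-8\eta}{2k}.
\end{equation}

\medskip
\emph{Step 3: the short pieces.} We claim that
$$\|f_{d,k}\|_J\ll R^{O(1)}e^{-\theta_1R/2k}\qquad(2\le k\le k_*).$$
For $k<k_*$ this follows from \eqref{Wb} and \eqref{betalow}, since $f_{d,k}$ is supported in $[(1-\eta)\nu_{k+1},\nu_k]$. For $k=k_*$ it follows from \eqref{Wa} and \eqref{hnorm}, since $c_1\ge1/k_*$.

We apply Proposition \ref{mollified} with $h=h_0$, $a=(1-3\eta)/(2k-1)$ and $\xi=\eta/(2k-1)$. Here $\vartheta\le(1+\eta)(1-2\eta)\le1-\eta$, and so
$$\frac1D\sum_{d\in\DD}|M_d(h_0)S_d(f_{d,k})|^{2k}\ll R^{O(1)}e^{-\theta_1R}.$$
Thus outside a small set,
\begin{equation}\label{good2}
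|M_d(h_0)S_d(f_{d,k})|\le2^{-k-1}\qquad(2\le k\le k_*).
\end{equation}

\medskip
\emph{Step 4: the long pieces.} On the support of $g_{d,j}$ we have both $\nu\ge(1-\eta)\nu_2$ and $\nu\ge1-2^{2-j}$. Since $2^j\le\LL$, the bounds \eqref{Wb}, \eqref{Wc} and \eqref{betalow} with $k=1$ give
$$\|g_{d,j}\|_J\ll R^{O(1)}e^{-\theta_1R/2}\,2^{(J-K)j}.$$
For $j<j_*$, the function $g_{d,j}$ vanishes on $[1-2^{-j},\infty)$. We apply Proposition \ref{mollified} with $k=1$, $h=h_j$, $\xi=2^{-j-1}$, $a=1-\xi$, and $2^{-j}b$ in place of $b$. Then $\vartheta\le1-2^{-j-2}$, and
$$\LL^CD^{\vartheta-1}\le\LL^C\exp(-2^{-j-2}\LL)\ll2^{Cj}.$$
Using \eqref{hnorm}, we obtain
$$\frac1D\sum_{d\in\DD}|M_d(h_j)S_d(g_{d,j})|^2\ll R^{O(1)}e^{-\theta_1R}\,2^{(8J+C-2K)j}.$$
For $j=j_*$ the same bound follows from Lemma \ref{unmollified}, because $M_d(h_{j_*})=1$ and $\LL\asymp2^{j_*}$. Our choice of $K$ ensures that $12J+8+C-2K<0$. By Chebyshev's inequality and a summation over $j$, outside a small set we have
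\begin{equation}\label{good3}
|M_d(h_j)S_d(g_{d,j})|\le e^{-\eta R}4^{-(J+2)j-1}\qquad(1\le j\le j_*).
\end{equation}

\medskip
\emph{Step 5: conclusion.} Let $d$ satisfy \eqref{good1}, \eqref{good2} and \eqref{good3}. For $1\le j\le j_*$,
$$|M_d(h_0)S_d(g_{d,j})|=\frac{|M_d(h_0)S_d(h_j)|\,|M_d(h_j)S_d(g_{d,j})|}{|M_d(h_j)S_d(h_j)|}\le2\cdot4^{-j-1}.$$
By \eqref{partition},
$$|M_d(h_0)S_d(W_d)|\ge\frac12-\sum_{k\ge2}2^{-k-1}-2\sum_{j\ge1}4^{-j-1}=\frac1{12}.$$
Hence $S_d(W_d)\ne0$, and \eqref{vanish} shows that $\ran(E_d)<R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
We first recall why the root numbers are equidistributed. Each squarefree $d$ is uniquely $d_0d_1$, where $d_0\mid q$ has either sign, $(d_1,q)=1$ and $d_1\equiv1\bmod4$. By \cite[(23.48)]{IK},
$$\varepsilon_d=\varepsilon_{d_0}\operatorname{sgn}(d_1)\Big(\frac{d_1}{N_{E_{d_0}}}\Big),$$
and for given $d_0$ the Kronecker symbol depends only on $d_1\bmod4q$. In a reduced class modulo $4q$, the numbers of positive and of negative squarefree integers of size at most $y$ differ by $O(y^{1/2})$. Thus $\ran(E_d)$ is even for a proportion $\frac12+O(D^{-1/2})$ of the squarefree $|d|\le D$.

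Let $\Delta(D)$ be the proportion of these $d$ with $\ran(E_d)\ge2$. Let $\phi(r)$ be $r^k$ or $z^r$, and choose $0<\theta'<\theta<\theta_0$ with $\phi(r)\ll e^{\theta'r}$. Theorem \ref{tail}, with an exponent between $\theta$ and $\theta_0$, shows that the average of $e^{\theta\ran(E_d)}$ is bounded. Applying H\"older's inequality to the twists of rank at least $2$, we get
\begin{equation}\label{final}
\frac1{N(D)}\sums_{|d|\le D}\phi(\ran(E_d))=\frac{\phi(0)+\phi(1)}2+O\big(\Delta(D)^{1-\theta'/\theta}+D^{-1/2}\big).
\end{equation}
The condition $(d,N_E)=1$ only restricts $d_0$, and defines a set of positive density. So \eqref{final} also holds for the average over that set. By Theorem A we have $\Delta(D)\to0$, and Theorem \ref{main} follows.

For $E$ as in Theorem \ref{rate}, the number of $0<|d|\le D$ for which $E_d$ has $2^\infty$-Selmer corank at least $2$ is $\ll D\exp(-c\sqrt{\log\log\log D})$ for some $c>0$, by \cite[Remark 1.3]{Sm1}. The first assertion of Theorem A gives the same bound for $D\Delta(D)$, and Theorem \ref{rate} follows from \eqref{final}.
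\end{proof}

\begin{proof}[Proof of Theorem \ref{ecrh}]
Let $R\le\LL$ be a large integer, let $x=D^{8/R}$, and put
$$U_m=\sum_{p\le x}\frac{\lambda(p)\chi_m(p)\log p}{\sqrt p}\Big(1-\frac{\log p}{\log x}\Big).$$
Apply the explicit formula with the Fej\'er kernel, as in \cite[Section 2]{HB2}. Under ECRH every zero contributes nonnegatively. Bounding the higher prime powers and the primes dividing $q$ trivially, we obtain for $d\in\DD$
$$\ran(E_d)\log x\le2\LL+2|U_d|+O(\log x).$$
Thus $\ran(E_d)\ge R$ forces $|U_d|\ge\frac R4\log x$.

Take $k=\lfloor R/32\rfloor$, so that $x^{2k}\le D^{1/2}$. Khintchine's inequality gives $\EE\,U_\XX^{2k}\le(Ck\log^2x)^k$. By \eqref{short} and Chebyshev's inequality, the number of $d\in\DD$ with $\ran(E_d)\ge R$ is $\ll D(C/R)^k$, which is $\ll_\theta De^{-\theta R}$ for every $\theta$. As in the proof of Theorem \ref{tail}, this gives \eqref{tailbound} for every $\theta$. The proof of \eqref{final} then applies to every $z$.
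\end{proof}

\begin{thebibliography}{BCDT}

\bibitem[BCDT]{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\mathbb Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001), 843--939.

\bibitem[BT]{BT} A. Burungale and Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem[Fi]{Fi} D. Fiorilli, \emph{A conditional determination of the average rank of elliptic curves}, arXiv:1403.7108.

\bibitem[Go]{Go} D. Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, Lecture Notes in Math. 751, Springer, 1979, 108--118.

\bibitem[HB1]{HB1} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.

\bibitem[HB2]{HB2} D. R. Heath-Brown, \emph{The average analytic rank of elliptic curves}, Duke Math. J. 122 (2004), 591--623.

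\bibitem[HM]{HM} D. R. Heath-Brown and P. Michel, \emph{Exponential decay in the frequency of analytic ranks of automorphic $L$-functions}, Duke Math. J. 102 (2000), 475--484.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip}, J. Reine Angew. Math. 526 (2000), 1--34.

\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), 697--733; arXiv:2208.07343.

\bibitem[MW]{MW} S. J. Miller and S. Wong, \emph{Moments of the rank of elliptic curves}, Canad. J. Math. 64 (2012), 151--182.

\bibitem[OA1]{OA1} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, September 2026, \texttt{github.com/openai/math}.

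\bibitem[OA2]{OA2} OpenAI, \emph{The mean analytic rank of quadratic twists of elliptic curves}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ri]{Ri} T. J. Rivlin, \emph{Chebyshev polynomials}, second edition, Wiley, 1990.

\bibitem[Sm1]{Sm1} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem[Sm2]{Sm2} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem[So]{So} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000), 447--488.

\end{thebibliography}

\end{document}
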